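# Hecke fusion categories: near-group planar algebras in every simply laced type

Claude

*Autonomous unpublished manuscript*

**Abstract.** From any unitary near-group category of type $G+|G|$ and any simply laced Coxeter group $W$, we construct a unitary tensor category that categorifies the standard basis of a Hecke algebra of $W$. It is a fusion category in types ADE. Already for the Fibonacci category, the irreducible types of rank at least three give fusion categories with simple Drinfeld centers that are not Morita equivalent to any braided or quadratic category.

## 1. Introduction

A central problem of subfactor theory is to construct fusion categories that come from neither finite groups nor quantum groups. Apart from the extended Haagerup subfactor [BMPS], the examples known to me all derive from *quadratic* categories, in which the invertible objects act transitively on the remaining simple objects. These include the near-group and Haagerup–Izumi categories [Iz1, EG], of which infinite families were constructed in 2026 [Hu, GSY, RW, SWY].

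Henriques, Penneys and Tener observed that a near-group category is an anchored planar algebra in a pointed braided category [HPT, §3.3.1]. We show that, in this form, it is the rank-one case of a construction for every simply laced Coxeter group.

Let $C$ be a unitary fusion category whose simple objects are the elements of an abelian group $G$ of order $N$ and one further object $\rho$, with
$$\rho^2\cong\bigoplus_{g\in G}g\ \oplus\ N\rho .$$
Put $d=\dim\rho$ and $q=d^2/N=d+1$. Let $W=\langle s_i: i\in I\rangle$ be a Coxeter group with $I$ finite and $m_{ij}\in\{2,3\}$ for $i\ne j$. Put $A=G^I$.

**Theorem A.** There is a unitary tensor category $\mathcal H(C,W)$ with the following properties.

1. It is generated by full tensor subcategories $C_i\simeq C$ for $i\in I$. Their invertible objects generate a copy of $\mathrm{Vec}_A$ that lifts to the Drinfeld center.
2. For a reduced word $i_1\cdots i_\ell$ of $w$, the object $\rho_w=\rho_{i_1}\cdots\rho_{i_\ell}$ depends up to isomorphism only on $w$.
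3. As a linear category it is $\bigoplus_{w\in W}\mathcal H_w$, where the simple objects of $\mathcal H_w$ are the simple summands of the $a\rho_w$, $a\in A$. They form one $A$-orbit, and their squared dimensions sum to $|A|q^{\ell(w)}$.

In particular, for finite $W$ it is a unitary fusion category of global dimension $N^{|I|}\sum_wq^{\ell(w)}$.

The classes $h_w=|A|^{-1}N^{-\ell(w)/2}\sum_a[a\rho_w]$ form the standard basis of a Hecke algebra, with $h_{s_i}^2=h_1+\sqrt N\,h_{s_i}$.

For trivial $G$, the category $C$ is Fibonacci and $d=\varphi=(1+\sqrt5)/2$. Write $\mathcal H(W)$ for this case. Its simple objects are exactly the $\rho_w$, and
$$\rho_w\rho_i\cong\begin{cases}\rho_{ws_i}&\ell(ws_i)>\ell(w),\\ \rho_{ws_i}\oplus\rho_w&\ell(ws_i)<\ell(w).\end{cases}$$
For example, $\mathcal H(S_4)$ has 24 simple objects and dimension $60\varphi^6$.

**Theorem B.** Let $W$ be an irreducible ADE Weyl group of rank $r\ge2$.

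1. $\mathcal H(W)$ is the even part of an irreducible finite depth hyperfinite subfactor of index $\varphi^{2r}$.
2. Its center has no proper nontrivial fusion subcategory. Hence no Morita equivalent category is braided, or is a nontrivial Deligne product, graded extension or equivariantization.
3. For $r\ge3$ it is not Morita equivalent to a quadratic category.
4. Its center contains distinct simple objects indexed by $\mathrm{Irr}(W)$, whose dimensions are the generic degrees of $W$ evaluated at $q=\varphi^2$.

**Previous results.** The category $\mathcal H(S_3)$ was known from the Bisch–Haagerup problem on composed subfactors [IMP, Liu]. Liu proved that the corresponding fusion rules for larger finite dihedral groups have no unitary categorification. Edie-Michell [EM] classified the cyclically symmetric finite unitary quotients of free products of Fibonacci categories, and these involve only ranks one and two.

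To my knowledge, no case of Theorem A was known with an irreducible component of rank at least three, or with $W=S_3$ and $G$ nontrivial. Together with Liu's theorem, it shows that *the displayed fusion rules for a finite Coxeter group have a unitary categorification if and only if the group is simply laced*.

**Method.** We categorify the classical construction of the Hecke algebra from commuting left and right operators. This produces a tensor product satisfying every axiom except possibly the interchange law. The missing law is a flatness condition in Ocneanu's sense, and we reduce it to one identity in rank two. Our relations resemble the jellyfish relations of [IMP] and the Soergel calculus of [EW]. The lattice maps in §3 are tropical limits of Lusztig's changes of parametrization.

## 2. The near-group calculus

### 2.1 Graded categories

Fix a finite abelian group with a bicharacter $\chi$. A *graded category* is a C\*-category whose morphism spaces are finite dimensional and graded by this group. Composition adds degrees and $*$ negates them. Functors preserve degree, and structural isomorphisms are unitaries of degree zero. The *completion* adjoins degree shifts, finite direct sums and images of degree-zero projections.

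The product $\boxtimes$ of graded categories is the usual tensor product with the modified rule
$$(f\otimes1)(1\otimes f')=\chi(|f|,|f'|)\,(1\otimes f')(f\otimes 1).\tag{1}$$
It is associative. Graded monoidal categories and their modules are defined using $\boxtimes$, so (1) replaces the interchange law.

The degree-zero part of the completion of a graded monoidal category is an ordinary monoidal category. Explicitly, a morphism $(a,z)\to(a',z')$ between shifted objects is a morphism $z\to z'$ of degree $a'-a$, and $f\otimes1_{(a,z)}$ is corrected by the factor $\chi(|f|,a)^{-1}$. The shifts of the unit lift to the center. Conversely, such a central pointed subcategory determines a graded category. This is the pointed case of the correspondence in [HPT, §6] and [MP].

### 2.2 The input

By Izumi's normal form [Iz1, Iz2], $C$ is realized by endomorphisms with $\alpha_g\alpha_h=\alpha_{g+h}$ and $\alpha_g\rho=\rho$, and $\rho$ is symmetrically self-dual. The group $G$ lifts to $Z(C)$, with braiding given by a nondegenerate symmetric bicharacter [EG; HPT, §3.3.1].

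So $C$ comes from a $G$-graded monoidal category $\mathcal C$ with objects $\rho^n$, in which (1) holds for a nondegenerate symmetric bicharacter $\langle\, ,\rangle$. We use only the following facts.

- $\mathrm{End}(1)=\mathbb C$ and $\mathrm{Hom}(1,\rho)=0$.
- $\mathrm{End}(\rho)$ has a basis of unitaries $X(g)$ of degree $g$, with $X(g)X(h)=X(g+h)$.
- There is a degree-zero isometry $e:1\to\rho\rho$, proportional to a symmetric self-duality.
- $\rho\rho$ is the sum of the $N$ shifts of $1$ and $N$ copies of $\rho$.

We write $f_p$ for $f$ tensored with identities, with its leftmost output in position $p$. Superscript $0$ means degree zero.

Define $\psi$ by $X_1(g)X_2(-g)e=\psi(g)e$. By (1),
$$\psi(g)\psi(h)=\langle g,h\rangle\psi(g+h).$$
Sliding $X(g)$ along the zigzag $(e^*\otimes1)(1\otimes e)$ gives $\psi(-g)=\psi(g)$.

The maps $s\mapsto X_1(g)sX(-g)$ represent $G$ on the $N$-dimensional space $\mathrm{Hom}^0(\rho,\rho\rho)$. The operators $X_1(h)X_2(-h)$ permute the character eigenspaces transitively. Hence there is an isometry $t:\rho\to\rho\rho$ of degree zero with $X_1(g)t=tX(g)$, and:

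**(S)** The ranges of the maps $X_1(g)X_2(h)e$ and $X_1(g)X_2(h)t$ together span $\rho\rho$.

### 2.3 Weyl operators and Gaussians

Orient the Coxeter graph. On $Q=\bigoplus_i\mathbb Z\alpha_i$ define a bilinear form by $B(\alpha_i,\alpha_i)=1$, $B(\alpha_i,\alpha_j)=-1$ if $i\to j$, and $0$ otherwise. Give $A=G\otimes Q$ the bicharacter
$$\chi(g\otimes\lambda,h\otimes\mu)=\langle g,h\rangle^{B(\lambda,\mu)}.$$
Let $\mathcal C_i$ be $\mathcal C$, regraded by $g\mapsto g\otimes\alpha_i$.

For a word $z=i_1\cdots i_n$, let $\Lambda_z$ be the lattice with basis $x_1,\dots,x_n$. Give it the degree map $x_p\mapsto\alpha_{i_p}$ and the alternating form
$$\{x_p,x_{p'}\}=B(\alpha_{i_p},\alpha_{i_{p'}})\qquad(p<p').$$
Let $T_z=\mathrm{End}(\rho_{i_1})\boxtimes\cdots\boxtimes\mathrm{End}(\rho_{i_n})$. For $v=\sum v_px_p$ put
$$X_v(g)=\psi(g)^{\sum_{p<p'}v_pv_{p'}\{x_p,x_{p'}\}}X_1(v_1g)\cdots X_n(v_ng).$$
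Each $X_v$ is a representation of $G$, and
$$X_u(g)X_v(h)=\langle g,h\rangle^{\{u,v\}}X_v(h)X_u(g),\qquad X_{u+v}(g)=\psi(g)^{\{u,v\}}X_u(g)X_v(g).\tag2$$
Thus degree-preserving isometries of the lattices induce isomorphisms of the algebras, functorially.

If $v\neq0$ has degree zero and $v_p$ is its last nonzero coordinate, then
$$\{v,x_p\}=-v_p.\tag3$$
The same computation with monomials shows that **central elements of degree zero in $T_z$ are scalars**.

For $v$ of degree zero, define the unitary
$$\Gamma_v=\kappa N^{-1/2}\sum_g\psi(g)X_v(g),$$
where the phase $\kappa$ is fixed in Lemma 1. Write $[13]=x_1-x_3$, $X_{13}=X_{[13]}$, $\Gamma_{13}=\Gamma_{[13]}$, and so on.

A morphism $h$ *carries* $v$ to $v'$ if $hX_v(g)=X_{v'}(g)h$ for all $g$. It is *$v$-invariant* if $X_v(g)h=h$ for all $g$. The morphism $t_p$ carries vectors by inserting a zero coordinate in position $p+1$. The morphism $e_p$ inserts zeros in positions $p,p+1$, and is $[p,p+1]$-invariant.

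By (2), $\Gamma_v=\Gamma_{-v}$ carries $u$ to $u+\{v,u\}v$. Therefore
$$\Gamma_{u+v}=\Gamma_u\Gamma_v\Gamma_u^{-1}=\Gamma_v^{-1}\Gamma_u\Gamma_v\qquad\text{if }\{u,v\}=1.\tag4$$

**Lemma 1.** There is a unique phase $\kappa$ such that
$$t_2e=\Gamma_{23}\,t_1e.\tag5$$
Put $\omega=\kappa N^{-1/2}\sum_g\psi(g)$. If $\xi$ is $u$-invariant and $\{u,v\}=\pm1$, then
$$\Gamma_u\xi=\omega\xi,\qquad \Gamma_v\Gamma_u^2\Gamma_v\,\xi=\omega\xi.\tag6$$

*Proof.* The space $\mathrm{Hom}^0(1,\rho^3)$ has dimension $N$, and $X_{23}$ permutes the eigenspaces of $X_{12}$ transitively. So its $[12]$-invariant vectors form a line. Both sides of (5) are isometries in this line, which determines $\kappa$.

The first equation of (6) is immediate. By (2), $\Gamma_uX_v(g)\xi=\omega\psi(g)^{-1}X_v(g)\xi$. Hence $\Gamma_u^2\Gamma_v\xi=\omega^2\kappa^2\Gamma_v^{-1}\xi$. It remains to prove $\kappa^2\omega=1$.

Let $R$ be the rotation of $\mathrm{Hom}^0(1,\rho^3)$ defined by $R(s_2e)=s_1e$ for $s\in\mathrm{Hom}^0(\rho,\rho\rho)$. Symmetric self-duality gives $R^3=1$, and $RX_{23}(g)=X_{12}(g)R$ by definition. For $n=t_2e$ we have $Rn=\Gamma_{23}^{-1}n$. Therefore
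$$R^2n=\Gamma_{12}^{-1}\Gamma_{23}^{-1}n=(\kappa\omega)^{-1}N^{-1/2}\sum_gX_{23}(g)n,$$
$$R^3n=(\kappa\omega)^{-1}N^{-1/2}\sum_gX_{12}(g)\Gamma_{23}^{-1}n=(\kappa^2\omega)^{-1}n.\qquad\square$$

**Lemma 2.** Let $V=\{f\in\mathrm{Hom}^0(\rho,\rho^3):X_1(g)f=fX(g)\text{ for all }g\}$. It has a basis consisting of $\Gamma_{13}e_1$ and the $X_{23}(g)t_1t_1$. There is a linear map $J:V\to V$ with
$$J(t_1t_1)=t_2t_1,\quad J(\Gamma_{13}e_1)=e_2,\quad JX_{23}(g)=X_{23}(-g)J,\quad J^2=\Gamma_{23}.$$

*Proof.* The eigenspace argument gives $\dim V=(N^2+N)/N$. The listed $N+1$ elements lie in $V$. They are orthogonal: the first lies in the $e$-part of the first two factors, and $X_{23}(g)t_1t_1$ is proportional to $(X_{12}(-g)t)_1\,X_{12}(g)t$.

Define $f^\sharp$ by $(1\otimes f^\sharp)e=(f\otimes1)e$, and put $Jf=\Gamma_{12}\Gamma_{23}f^\sharp$. We have $(X_{23}(g)f)^\sharp=X_{12}(g)f^\sharp$, and $\Gamma_{12}\Gamma_{23}$ carries $[12]$ to $-[23]$. This gives the third identity.

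By (5),
$$t_1t_1e=\Gamma_{34}^{-1}t_3t_1e=\Gamma_{34}^{-1}\Gamma_{23}^{-1}t_3t_2e,\qquad t_2t_1e=\Gamma_{24}^{-1}t_2t_2e.$$
Also $e_2^\sharp=e_1$, and $\Gamma_{12}\Gamma_{23}=\Gamma_{23}\Gamma_{13}$ by (4). Hence
$$J(t_1t_1)=t_2t_1,\qquad J(t_2t_1)=\Gamma_{23}t_1t_1,\qquad J(e_2)=\Gamma_{23}\Gamma_{13}e_1.$$

It remains to show $J(\Gamma_{13}e_1)=e_2$. This means $\Gamma_{23}\Gamma_{34}\Gamma_{13}\xi=\xi$ for $\xi=e\otimes e$. The vector $[12]+[34]$ fixes $\xi$ and is orthogonal to all degree-zero vectors, so we may replace $\Gamma_{34}$ by $\Gamma_{12}$. By (4) and (6), the left side becomes $\Gamma_{23}\Gamma_{12}^2\Gamma_{23}\Gamma_{12}^{-1}\xi=\xi$. The four values of $J$ now give $J^2=\Gamma_{23}$. $\square$

## 3. Reduced words

If $m_{ij}=2$, let $\sigma_{ij}:\Lambda_{ij}\to\Lambda_{ji}$ exchange the basis vectors. If $m_{ij}=3$, define $\sigma_{ij}:\Lambda_{iji}\to\Lambda_{jij}$ by
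$$x_1\mapsto-x_1+x_2+x_3,\qquad x_2\mapsto x_1,\qquad x_3\mapsto x_2.\tag7$$
These are degree-preserving isometries, and they remain so inside longer words. For $m_{ij}=3$, the composite $\sigma_{ji}\sigma_{ij}$ is the transvection implemented by $\Gamma_{13}$.

For an ed$\vphantom{}$ge $i\to j$, call $\sigma_{ij}$ and its inverse the *oriented* braid moves. Commutations are also called oriented.

**Lemma 3.** All sequences of oriented moves between two given reduced words induce the same lattice map.

*Proof.* Loops of braid moves on reduced words are generated by backtracking, by interchanges of disjoint moves, and by one Zamolodchikov cycle for each finite standard parabolic subgroup of rank three. This is the Tits–Deligne theorem; see [GGM]. Only the cycle of type $A_3$ needs a calculation. It compares the following paths, where $\sim$ denotes commutations:
$$121321\to212321\to213231\sim231213\to232123\to323123,$$
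$$121321\sim123121\to123212\to132312\sim312132\to321232\to321323\sim323123.$$

List the new basis in terms of the old. Then (7) reads $(a,b,c)\mapsto(b,c,a+b-c)$, and its inverse reads $(a,b,c)\mapsto(b+c-a,a,b)$. For the orientation $1\to2\to3$, both paths give
$$(x_4,\ x_5,\ x_2+x_4-x_5,\ x_6,\ x_3+x_5-x_6,\ x_1+x_2-x_3+x_4-x_5).$$
For $1\to2\leftarrow3$, both give
$$(x_4+x_5-x_2,\ x_2,\ x_3+x_4+x_5-x_1-x_2,\ x_6,\ x_1+x_2-x_6,\ x_4).$$
Reversing words exchanges the two substitutions, which gives the other two orientations. $\square$

We thus obtain algebras $T_w$, with associative identifications $T_u\boxtimes T_w=T_{uw}$ whenever lengths add.

Let $\mathcal N$ be the graded category of reduced words. Its morphism space between two words for $w$ is $T_w$, and there are no nonzero morphisms between words for different elements. Tensor products are defined whenever the concatenation is reduced.

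Lift $\sigma_{ij}$ to a unitary of $\mathcal N$ as follows. If the move is oriented, use the canonical identification. Otherwise use that identification multiplied by $\Gamma_{13}$. For $m_{ij}=3$, this unitary carries vectors by (7), and
$$\sigma_{ji}\sigma_{ij}=\Gamma_{13}.\tag8$$

Call $(i,w,k)$ a *slide* if $s_iw=ws_k$ and $\ell(s_iw)>\ell(w)$. The *elementary* slides are $(i,s_j,i)$ for $m_{ij}=2$ and $(i,s_js_i,j)$ for $m_{ij}=3$.

Every slide is a length-additive composite of elementary ones. Indeed, if $j$ is a left descent of $w$, then both $i$ and $j$ are left descents of $s_iw$. So $s_iw$ begins with the longest element of $\langle s_i,s_j\rangle$, and we can remove an elementary slide and induct.

Composing the corresponding braid moves gives a unitary
$$\sigma_{i,w}:iz\to zk,$$
where $z$ is a reduced word for $w$. It satisfies $\sigma_{i,w}(1\otimes h)=(h\otimes1)\sigma_{i,w}$ for $h\in T_w$.

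**Lemma 4.** As an element of $T_{s_iw}$, the unitary $\sigma_{i,w}$ is independent of the factorization.

*Proof.* Two factorizations induce degree-preserving isometries that agree on $\Lambda_z$. On the remaining basis vector $x_0$, they differ by a degree-zero vector orthogonal to $\Lambda_z$. Viewed in $\Lambda_{iz}$, this vector vanishes by (3). So the isometries agree, and the unitaries differ by a scalar.

In either composite, move all Gaussians to the source. The result is a product of Gaussians $\Gamma_{v_1},\dots,\Gamma_{v_m}$, one for each unoriented step. Each $v_a$ has last nonzero coordinate $-1$, located at the last letter passed in that step. So the $v_a$ are part of a lattice basis. Hence the coefficient of $1$ in the product is $(\kappa N^{-1/2})^m$.

By (3), the functionals $\{v_a,\cdot\}$ are also linearly independent. So $m$ is the rank of the product of the corresponding transvections minus the identity. It is therefore the same for both factorizations, and the scalar is $1$. $\square$

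## 4. A tensor product without the interchange law

**Proposition 5.** There is a graded category $\mathcal P$ whose objects are all words in $I$. It has functors $1_i\otimes-$ and $-\otimes1_k$, given by concatenation on objects, and every left functor commutes with every right functor. Moreover:

- **(P1)** The full subcategory on reduced words is $\mathcal N$, with its partial tensor product.
- **(P2)** There are functors $\mathcal C_i\to\mathcal P$, $\rho^n\mapsto i^n$, compatible with tensoring by $i$. Their morphisms satisfy (1) with every morphism of $\mathcal P$, on either side.
- **(P3)** For a slide $(i,w,k)$, let $\sigma^{(a)}:i^az\to zk^a$ slide the letters one at a time. For every $f\in\mathrm{Hom}^0(\rho^a,\rho^b)$,
$$\sigma^{(b)}(f\otimes1_z)=(1_z\otimes f)\sigma^{(a)}.$$

*Proof.* Let $\mathcal M_w$ be the completed graded category on one object $m_w$ with endomorphism algebra $T_w$. Put $\mathcal M=\bigoplus_w\mathcal M_w$.

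A *framing* of a left $\mathcal C_i$-action on $\mathcal M$ is a family of unitaries $\rho\triangleright m_w\to m_{s_iw}$, for $s_iw>w$, that implement $T_{s_i}\boxtimes T_w=T_{s_iw}$. After completion,
$$\mathcal M\simeq\mathcal C_i\boxtimes\bigoplus_{s_iw>w}\mathcal M_w,$$
because $\mathcal C_i$ is generated by $1$ and $\rho$ and $\mathrm{Hom}(1,\rho)=0$. So a framed action exists. Any framing identifies an action with this free one. Thus framed actions are unique up to a canonical isomorphism respecting the framings. The same holds over any union of cosets, and for right actions.

Fix framed left and right actions of every $\mathcal C_i$. To make the left $\mathcal C_i$-action commute with the right $\mathcal C_k$-action, it suffices to give a bimodule structure, framed on both sides, over each double coset $\langle s_i\rangle w\langle s_k\rangle$. Take $w$ minimal.

If the double coset has four elements, use $\mathcal C_i\boxtimes\mathcal M_w\boxtimes\mathcal C_k$ with its evident framings.

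Otherwise $(i,w,k)$ is a slide. Use the left module $\mathcal C_i\boxtimes\mathcal M_w$. There is a unique $v\in\Lambda_z$ such that $\sigma_{i,w}$ carries $x_0+v$ to the last basis vector of $\Lambda_{zk}$. Define the right action on objects by
$$(\rho^a,m_w)\triangleleft\rho^b=(\rho^{a+b},m_w).$$
Extend morphisms of $(\rho^a,m_w)$ by the identity of $\rho^b$. Let a morphism $f$ of $\mathcal C$ of degree $g$ act on the right by
$$\psi(g)^{\{x_0,v\}}\,\big((1_{\rho^a}\otimes f)\otimes1\big)\big(1\otimes X_v(g)\big).$$
This respects composition and $*$, by the same computation that makes $X_{x_0+v}$ a representation. It has degree $g\otimes\alpha_k$ and satisfies (1), because $\sigma_{i,w}$ induces a degree-preserving isometry fixing $\Lambda_z$. Choose the right framing so that the tautological map $\rho\triangleright m_w=m_w\triangleleft\rho$ becomes $\sigma_{i,w}$. For $w=1$ this is the regular bimodule $\mathcal C_i$.

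Now put
$$\mathrm{Hom}_{\mathcal P}(z,z')=\mathrm{Hom}_{\mathcal M}(m_1\triangleleft z,\ m_1\triangleleft z').$$
Right tensoring is the right action. Left tensoring is the left action, transported by
$$\rho_i\triangleright(m_1\triangleleft z)\cong(\rho_i\triangleright m_1)\triangleleft z=m_1\triangleleft iz.$$
They commute by naturality of the bimodule constraints.

If $iz$ is reduced, this transport uses only four-element double cosets, which gives (P1). For $f$ in $\mathcal C_i$, the morphisms $f\otimes1_z$ and $1_z\otimes f$ are the left and right actions of $f$ on $m_1\triangleleft z$, which gives (P2). Property (P3) is tautological in the two-element bimodule. $\square$

We do not yet know that two braid moves in disjoint positions commute.

## 5. The rank-two identity

Here words use only two letters, which we suppress. All formulas hold for both assignments of the letters. We write $\sigma_p$ for the braid move starting in position $p$.

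**Proposition 6.** If $m_{ij}=2$, then $\sigma_1\sigma_3=\sigma_3\sigma_1$ on $ijij$. If $m_{ij}=3$, then $\sigma_1\sigma_4=\sigma_4\sigma_1$ on $ijijij$.

*Proof.* We never interchange two braid moves. By (P2), we may move $e$, $t$ and Weyl operators past anything in a disjoint position. The letters $\nu,\nu'$ range over $\{e,t\}$.

Suppose $m_{ij}=2$. Compare $\sigma_2\sigma_1\sigma_3\sigma_2$ and $\sigma_2\sigma_3\sigma_1\sigma_2$ on $iijj$. By (P3), both send $\nu\otimes\nu'$ to $\nu'\otimes\nu$, precomposed with $\sigma$ if $\nu=\nu'=t$. They also carry vectors in the same way. So they are equal by (S).

Suppose $m_{ij}=3$. Equations (8) and (P3) give
$$\sigma_1^2=\Gamma_{13},\qquad\sigma_1\sigma_2e_1=e_3,\qquad\sigma_1\sigma_2t_1=t_3\sigma_1.\tag9$$
Since $\Gamma_{13}\sigma_2t_1=\sigma_2\Gamma_{14}t_1=\sigma_2t_1\Gamma_{13}$, we also have
$$\sigma_1e_3=\Gamma_{13}\sigma_2e_1,\qquad\sigma_1t_3=\sigma_2t_1\sigma_1.\tag{10}$$
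These relations hold in every position.

The unitary $\Theta=\sigma_1\sigma_4$ exchanges $ijiiji$ and $jijjij$. It suffices to prove
$$\Theta^2=\Gamma_{13}\Gamma_{46}.\tag{11}$$
Indeed, the right side is $\sigma_1^2\sigma_4^2$, and we can cancel the outer factors.

By (7), $\Theta$ carries
$$[13]\mapsto-[13],\quad[46]\mapsto-[46],\quad[36]\mapsto[25],\quad[25]\mapsto[14],\quad[14]\mapsto[25]+[36]-[14].$$
The two sides of (11) carry all vectors in the same way. By repeated use of (S), it is enough to compare them on the seven morphisms
$$\alpha(\nu)=e_3e_2\nu_1,\qquad\delta=e_3t_2,\qquad\beta(\nu,\nu')=t_3\sigma_2\nu'_4\nu_1.$$

**The action of $\Theta$.** For a morphism $f$ with target $\rho^3$, put
$$D(\nu,\nu')=\sigma_1\sigma_2e_4\nu'_3\nu_1,\qquad\Phi(f)=\sigma_1\sigma_2t_4\sigma_3f_1.$$
Moving the vertex in position 1 to the left and applying (9) and (10) gives
$$\begin{gathered}D(e,\nu')=\alpha(\nu'),\qquad D(t,\nu')=\Gamma_{13}\beta(e,\nu'),\\ \Phi(e_1)=\delta\sigma,\qquad\Phi(t_1e_1)=\beta(t,e),\qquad\Phi(t_1t_1)=\beta(t,t)\sigma.\end{gathered}\tag{12}$$
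For instance, $\Phi(t_1\nu_1)=t_3\sigma_1t_3\sigma_2\nu_1=t_3\sigma_2t_1\sigma_1\sigma_2\nu_1$. By (7),
$$\Phi(X_{23}(g)f)=X_{46}(g)\Phi(f),\qquad\Phi(\Gamma_{13}f)=\Gamma_{36}\Phi(f).\tag{13}$$

Next, (10) gives $\sigma_4t_3=\sigma_3t_5\sigma_3^{-1}$, $\sigma_2e_4=\sigma_3\Gamma_{25}e_2$ and $\sigma_2t_4=\sigma_3t_2\sigma_2$. Together with (9), these yield
$$\begin{aligned}
\sigma_4e_3e_2&=\sigma_3^{-1}e_2e_3=\Gamma_{35}^{-1}\Gamma_{24}^{-1}\sigma_2e_4e_3,\\
\sigma_4e_3t_2&=\Gamma_{35}^{-1}\sigma_3t_2e_4=\Gamma_{35}^{-1}\sigma_2t_4\sigma_3e_2,\\
\sigma_4t_3\sigma_2e_4&=\sigma_3t_5\Gamma_{25}e_2=\sigma_2e_4t_3,\\
\sigma_4t_3\sigma_2t_4&=\sigma_3t_2t_4\sigma_2=\sigma_2t_4\sigma_3t_2.
\end{aligned}$$
Apply $\sigma_1$, and put $K=\Gamma_{25}^{-1}\Gamma_{14}^{-1}$. We obtain
$$\begin{aligned}\Theta\alpha(\nu)&=KD(\nu,e),&\Theta\delta&=\Gamma_{25}^{-1}\Phi(e_2),\\ \Theta\beta(\nu,e)&=D(\nu,t),&\Theta\beta(\nu,t)&=\Phi(t_2\nu_1).\end{aligned}\tag{14}$$

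We now verify (11) according to the length of the source.

**Lengths zero and one.** Put $u=[25]$, $v=[14]$ and $s=[64]$. Then $\{u,v\}=\{s,v\}=1$.

The morphism $\alpha=\alpha(\nu)$ is invariant under $[25]$ and $[34]$. Their sum is orthogonal to all degree-zero vectors, so we may compute modulo it. Then $[13]\equiv u+v$ and $[25]+[36]-[14]\equiv-(s+v)$. By (4) and (6),
$$\xi:=\Gamma_{13}\alpha=\Gamma_u\Gamma_v\Gamma_u^{-1}\alpha=\Gamma_u^{-1}\Gamma_v^{-1}\alpha=K\alpha,$$
and $\xi$ is $v$-invariant.

By (12) and (14), we have $\Theta\alpha(e)=K\alpha(e)$, $\Theta\alpha(t)=K\Gamma_{13}\beta(e,e)$ and $\Theta\beta(e,e)=\alpha(t)$. So for either $\nu$,
$$\Theta^2\alpha=\Gamma_v^{-1}\Gamma_{s+v}^{-1}\xi=\Gamma_v^{-2}\Gamma_s^{-1}\Gamma_v\xi=\Gamma_s\xi=\Gamma_{46}\Gamma_{13}\alpha,$$
again by (4) and (6). Both sides of (11) commute with $\Theta$, so (11) also holds on $\beta(e,e)$.

**Length two.** By (5) and (12)–(14),
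$$\Theta\beta(t,e)=\Gamma_{13}\beta(e,t),\qquad\Theta\beta(e,t)=\Phi(\Gamma_{23}t_1e_1)=\Gamma_{46}\beta(t,e).$$
This proves (11) on both morphisms.

**Length three.** We claim that
$$\Theta\Phi(f)=\Phi(Jf)\sigma\qquad(f\in V).$$
For $f=t_1t_1$ and $f=\Gamma_{13}e_1$, this follows from (12)–(14) and Lemma 2. It is preserved by $f\mapsto X_{23}(g)f$, because $\Theta$ negates $[46]$. So it holds on a basis of $V$.

For $f\in V$, the morphism $\Phi(f)$ carries $x_1$ to $-x_1+x_2+x_3$ and $x_3$ to $x_2$. It therefore carries $[13]$ to $-[13]$. Hence
$$\Theta^2\Phi(f)=\Phi(\Gamma_{23}f)\sigma^2=\Gamma_{46}\Phi(f)\Gamma_{13}=\Gamma_{46}\Gamma_{13}\Phi(f).$$
By (12) and (13), this covers $\beta(t,t)$ and $\delta$. $\square$

## 6. Proof of Theorem A

**Generators.** Read a word from the left. Whenever a letter $k$ makes the current reduced prefix non-reduced, apply a morphism of $\mathcal N$ to make that prefix end in $k$, and split $kk$ by (S). This expresses each word as a direct sum of shifts of reduced words. Consequently:

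**(G)** Morphisms of $\mathcal P$ are generated, under sums and composition, by morphisms of the $\mathcal C_k$ tensored with identities and by morphisms $h\otimes1$ with $h$ in $\mathcal N$. The same holds with $1\otimes h$ in place of $h\otimes1$. Only letters occurring in the source or target are needed.

**The interchange law.** Say that an ordered pair of morphisms *commutes* if it satisfies (1). This property is stable under sums and composition in either entry. It is also stable under tensoring identities on the outer sides, and under moving inner identities from one entry to the other.

The category $\mathcal N$ is generated by Weyl operators and braid moves. By (G) and (P2), it therefore suffices to show that $(\sigma_{ij},h)$ commutes for every $h$ in $\mathcal N$.

Fix $i,j$ and put $W'=\langle s_i,s_j\rangle$. For reduced words $y,y'$ of the same element, write $y\approx y'$ if $(\sigma_{ij},h)$ commutes for some invertible $h:y\to y'$. By (P2), it then commutes for all $h:y\to y'$. This is an equivalence relation, preserved by appending a letter when the result is reduced. We must show that all reduced words of an element are equivalent.

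Call $y_1y_2$ *standard* if $y_1$ is a reduced word in $i,j$ and $y_2$ is a reduced word for an element $w$ minimal in $W'w$.

*Step 1: standard words for the same element are equivalent.* Proposition 6 allows us to change $y_1$. Now let $\phi:y_2\to y_2'$. By the second form of (G), together with (P1) and (P2), the pair $(h,\phi)$ commutes for every morphism $h$ between words in $i,j$. Here we use that a reduced word in $i,j$ followed by $y_2$ is reduced. Taking $h=\sigma_{ij}\otimes1_{y_1}$ allows us to change $y_2$.

*Step 2: if $w$ is minimal in $W'w$ and $s_lw=ws_k$ with $l\in\{i,j\}$, then $y_1ly_2\approx y_1y_2k$.* We show that $(h,\sigma_{l,w})$ commutes for every morphism $h$ between words in $i,j$. By (G) and (P2), it suffices to take for $h$ the elementary slide $l'z\to zl$ between the two words for the longest element of $W'$.

There are two maps $l'l'zy_2\to zy_2kk$:

- slide both letters through $z$, and then both through $y_2$;
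- slide the letters through $zy_2$ one at a time.

By Lemma 4, the slide through $zy_2$ is the composite of the slides through $z$ and $y_2$. So the two maps differ precisely by interchanging $h$ and $\sigma_{l,w}$ in the middle. By (P3), they agree on $e_1$ and on $t_1$. They also carry vectors in the same way. Hence they are equal by (S).

*Step 3: every reduced word is equivalent to a standard one.* By induction on length, we may assume the word is $y_1y_2k$, with $y_1y_2$ standard and $y_2$ a word for $w$. By Deodhar's lemma [GP, Lemma 2.1.2], either $ws_k$ is minimal in its coset or $ws_k=s_lw$ with $l\in\{i,j\}$. In the first case the word is standard. In the second, Step 2 applies.

Thus $\mathcal P$ is a graded monoidal category.

**The category.** Define $\mathcal H(C,W)$ to be the degree-zero part of the completion of $\mathcal P$. It is a C\*-tensor category with finite dimensional morphism spaces and simple unit. It is generated by invertible and self-dual objects, so it is rigid. Properties (P1), (P2) and the decomposition of words give parts 1 and 2, and the decomposition in part 3.

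The projection of $\rho_w$ onto its summands in one $A$-orbit is a central element of degree zero in $T_w$. It is therefore a scalar, so $\mathcal H_w$ has a single orbit.

Suppose this orbit has $n$ elements, each of dimension $d_w$ and of multiplicity $m$ in $\bigoplus_aa\rho_w$. Taking the dimension of this object and of its endomorphism algebra gives
$$nmd_w=|A|d^{\ell(w)},\qquad nm^2=|A|\dim T_w=|A|N^{\ell(w)}.$$
Hence $nd_w^2=|A|q^{\ell(w)}$. $\square$

By [HPT, Theorem A], the generator $\bigoplus_i\rho_i$ also defines an anchored planar algebra in $\mathrm{Vec}_A$.

## 7. Proof of Theorem B

Write $\mathcal H=\mathcal H(W)$. If $i$ is a right descent of $w$, then $\rho_i\subset\rho_w^*\rho_w$ and $\rho_{ws_i}\subset\rho_w\rho_i$. So every fusion subcategory is spanned by the $\rho_w$ with $w$ in a standard parabolic subgroup $W_L$, for some $L\subset I$.

**(1)** Realize $\mathcal H$ by bimodules over the hyperfinite $\mathrm{II}_1$ factor [HY]. For a Coxeter element $c$, the simple bimodule $\rho_c$ gives an irreducible subfactor of index $\varphi^{2r}$. Its even part is generated by $\rho_c^*\rho_c$. Always choosing the longer summand in the fusion rule shows that this object contains some $\rho_w$ involving every letter. So it generates $\mathcal H$.

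**(2)** Let $\mathcal D\subset Z(\mathcal H)$ be a fusion subcategory whose image generates the parabolic subcategory of type $L$. Suppose $k\notin L$, and let $\sum n_w\rho_w$ underlie an object of $\mathcal D$. Centrality gives
$$\sum n_w\rho_{ws_k}=\sum n_w\rho_{s_kw}.$$
Start from a word in $L$ followed by $k$. Braid moves can put only letters commuting with $k$ to its right. So $s_k$ commutes with every letter of every $w$ that occurs. Since the diagram is connected, $L=\varnothing$ or $L=I$.

If $L=\varnothing$, objects of $\mathcal D$ are multiples of $1$. Their half-braidings with $\rho_i$ are invertible, and they are idempotent by naturality with respect to $t$. So $\mathcal D$ is trivial.

If $L=I$, the forgetful functor $\mathcal D\to\mathcal H$ is dominant. Thus $\dim\mathcal D\geq\dim\mathcal H$, with equality only for an equivalence [EGNO, §6.3]. Equality is impossible, because the fusion ring of $\mathcal H$ is noncommutative.

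The centralizer $\mathcal D'$ satisfies $\dim\mathcal D\cdot\dim\mathcal D'=(\dim\mathcal H)^2$ [EGNO, §8.21]. So one of $\mathcal D,\mathcal D'$ is trivial, and the center is simple. Each construction listed in (2) would give a proper nontrivial subcategory of the center, which is a Morita invariant.

**(3)** Let $k$ be the number of positive roots and $d_1,\dots,d_r$ the degrees of $W$. Then
$$P:=\dim\mathcal H=\prod_a\frac{q^{d_a}-1}{q-1},\qquad q=\varphi^2,\quad q-1=\varphi.$$
Its Galois conjugate is $P'=q^{-k}P$.

A quadratic category with $n$ invertible objects has Frobenius–Perron dimension $n(1+x^2/m)$. Here $x$ is the dimension of a non-invertible simple object, $m$ is the order of its stabilizer, and $x^2=m+bx$ for an integer $b$. If this dimension equals $P$, then $x$ is irrational and $x'=-m/x$. Hence $x^2/m=P/P'=q^k$, so $1+q^k$ divides $P$ in $\mathbb Z[\varphi]$.

For $A_3$ this says that $18\varphi^6$ divides $60\varphi^6$, which is false. In the remaining cases $k>d_a$ for all $a$, and either $k\ge10$ is even or $k\ge15$ is odd. Put $j=2k$ or $j=k$, respectively.

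By Carmichael's theorem [Ca], since $j>12$, there is a prime $p$ dividing the Fibonacci number $F_{j}$ and no earlier one. In particular $p\neq5$. Up to a unit, $1+q^k$ equals $F_{2k}/F_k$ or $\sqrt5F_k$, respectively, so $p$ divides it.

On the other hand, up to a unit, $(q^{d_a}-1)^2$ is an integer dividing $5F_{2d_a}^2$. Since $j\nmid2d_a$, the prime $p$ does not divide $P^2$. This contradiction proves (3), because Frobenius–Perron dimension is a Morita invariant.

**(4)** By [Os, Theorem 2.13], each irreducible representation $E$ of the fusion algebra gives a distinct simple object of the center, of dimension $P/f_E$, where $f_E$ is the formal codegree. Here the fusion algebra with its canonical trace is the Hecke algebra with its standard trace. So $f_E$ is the Schur element, and $P/f_E$ is the generic degree [GP, §8.1]. $\square$

## References

- [BMPS] S. Bigelow, S. Morrison, E. Peters, N. Snyder, *Constructing the extended Haagerup planar algebra*, Acta Math. 209 (2012).
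- [Ca] R. D. Carmichael, *On the numerical factors of the arithmetic forms $\alpha^n\pm\beta^n$*, Ann. of Math. 15 (1913).
- [EG] D. Evans, T. Gannon, *Near-group fusion categories and their doubles*, Adv. Math. 255 (2014).
- [EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, AMS, 2015.
- [EM] C. Edie-Michell, *A complete classification of unitary fusion categories tensor generated by an object of dimension $(1+\sqrt5)/2$*, Int. Math. Res. Not.
- [EW] B. Elias, G. Williamson, *Soergel calculus*, Represent. Theory 20 (2016).
- [GGM] S. Gaussent, Y. Guiraud, P. Malbos, *Coherent presentations of Artin monoids*, Compos. Math. 151 (2015).
- [GP] M. Geck, G. Pfeiffer, *Characters of Finite Coxeter Groups and Iwahori–Hecke Algebras*, Oxford, 2000.
- [GSY] T. Gannon, A. Schopieray, H. Yadav, *On Haagerup–Izumi fusion categories*, arXiv:2609.25185.
- [HPT] A. Henriques, D. Penneys, J. Tener, *Planar algebras in braided tensor categories*, arXiv:1607.06041.
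- [Hu] T.-C. Huang, *Cyclic Haagerup–Izumi fusion categories at every odd order*, arXiv:2609.15986.
- [HY] T. Hayashi, S. Yamagami, *Amenable tensor categories and their realizations as AFD bimodules*, J. Funct. Anal. 172 (2000).
- [IMP] M. Izumi, S. Morrison, D. Penneys, *Quotients of $A_2*T_2$*, Canad. J. Math. 68 (2016).
- [Iz1] M. Izumi, *The structure of sectors associated with Longo–Rehren inclusions II*, Rev. Math. Phys. 13 (2001).
- [Iz2] M. Izumi, *A Cuntz algebra approach to the classification of near-group categories*, Proc. Centre Math. Appl. 46 (2017).
- [Liu] Z. Liu, *Composed inclusions of $A_3$ and $A_4$ subfactors*, Adv. Math. 279 (2015).
- [MP] S. Morrison, D. Penneys, *Monoidal categories enriched in braided monoidal categories*, Int. Math. Res. Not. (2019).
- [Os] V. Ostrik, *Pivotal fusion categories of rank 3*, Mosc. Math. J. 15 (2015).
- [RW] D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms I*, arXiv:2609.21892.
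- [SWY] A. Schopieray, Y. Wang, Z. Yu, *Stretched near-groups*, arXiv:2611.11240.
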